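\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\pd}{\partial}
\newcommand{\LL}{\mathcal L}
\newcommand{\Nt}{\widetilde N}
\newcommand{\Ar}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\Gr}{\mathcal G}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ba}{\bar{\mathbf a}}
\newcommand{\bPsi}{\boldsymbol\Psi}
\newcommand{\pp}{\mathsf p}
\newcommand{\T}{{\mathsf T}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
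\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[Carleson coefficients that are measurable in time]{The parabolic Dirichlet and Regularity problems for Carleson coefficients that are only measurable in time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\om$ be a time-varying graph domain of Lewis--Murray type and let $\LL=-\pd_t+\divg(A\nabla\cdot)$. We impose the Dahlberg--Kenig--Pipher Carleson condition, with arbitrary norm, only on the oscillation of $A$ in space. In time $A$ is merely measurable. For these operators we find necessary and sufficient conditions for solvability.

The $L^p$ Dirichlet problem is solvable for some $p$ if and only if the time primitive of the normal entry $\nu\cdot A\nu$ is close to affine in the Carleson sense. The Regularity problem is solvable for some $p$ if and only if the same is true of the conormal vector $A^\T\nu$. Its range of exponents is then dual to that of the adjoint Dirichlet problem. Both conditions hold automatically if the spatial oscillation satisfies the Carleson condition with exponent $1$, and they can fail for every larger exponent.
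\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$. Let $\phi:\R^{n-1}\times\R\to\R$ be $\mathrm{Lip}(1,\frac12)$ with $D_t^{1/2}\phi$ in parabolic BMO, and put
\[
 \om:=\{(x,x_n,t):\ x_n>\phi(x,t)\}.
\]
On this Lewis--Murray domain we consider
\[
 \LL=-\pd_t+\divg(A\nabla\cdot),\qquad \LL^*=\pd_t+\divg(A^\T\nabla\cdot),
\]
where $A$ is real, bounded, measurable and uniformly elliptic, and need not be symmetric. We write $(D_\LL)_p$ and $(R_\LL)_p$ for the $L^p$ Dirichlet and Regularity problems.

For the heat equation the Dirichlet problem was solved by Lewis and Murray \cite{LM}, and their condition on $\phi$ is necessary \cite{BHMN}. The Regularity problem for constant coefficients is treated in \cite{HL,Nys06}. For variable coefficients there are two theories. In the first, $\om$ is a half-space and $A$ does not depend on $x_n$ \cite{AEN,DPU}. In the second, the oscillation of $A$ on space-time Whitney balls satisfies a Carleson condition. The Dirichlet problem is then solvable for some $p$ \cite{HLmem,DPP}, and Dindo\v s, Li and Pipher \cite{DLP} solved the Regularity problem on Lipschitz cylinders.

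Dindo\v s \cite{Din} recently showed that the space of Regularity data on $\om$ does not depend on the graph direction. He also proved a dichotomy: if $(D_{\LL^*})_{p'}$ is solvable, then either $(R_\LL)_p$ is solvable or $(R_\LL)_q$ fails for all $q$. The intended application, described there as work in progress, is the Regularity problem on $\om$ under the Carleson condition.

As far as we know, all these results under a Carleson condition require control of $A$ in time as well as in space. This excludes even $A=A(t)$. In the Sobolev theory of parabolic equations, by contrast, time regularity of the coefficients is known to be unnecessary \cite{Kr07}.\medskip

\emph{How much time regularity do the Dirichlet and Regularity problems need?}\medskip

We answer this exactly. Let $\delta(Z)$ be the parabolic distance from $Z\in\om$ to $\pom$. The Whitney ball $B_Z:=B_{\delta(Z)/2}(Z)$ is a cylinder $D_Z\times I_Z$. A function $g$ on $\om$ is a \emph{Carleson function} if it is bounded and $|g|^2dZ/\delta$ is a Carleson measure. Put
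\[
 A_Z(s):=\fint_{D_Z}A(Y,s)\,dY,\qquad
 \alpha(Z):=\Big(\fint_{B_Z}|A(Y,s)-A_Z(s)|^2\,dY\,ds\Big)^{1/2}.
\]
Our standing hypothesis is
\begin{equation}\label{E.S}
 \alpha\ \text{ is a Carleson function.}
\end{equation}
It never compares the values of $A$ at two different times.

For a bounded function $g$ on an interval $I$, with primitive $\mathsf G$, let
\[
 \tau_I(g):=\frac1{|I|}\ \min_{l\ \mathrm{affine}}\Big(\fint_I|\mathsf G-l|^2\Big)^{1/2}.
\]
This is a negative Sobolev norm modulo constants, so rapid oscillations of $g$ contribute little to it, whatever their amplitude. Let $\rho$ be the regularised distance of \S\ref{ss.rho}. The field $\nu:=\nabla\rho$ is an averaged inner normal, equal to $e_n$ on the half-space. Define
\[
 \tau_D(Z):=\tau_{I_Z}\big(\nu(Z)\cdot A_Z\nu(Z)\big),\qquad
 \tau_R(Z):=\tau_{I_Z}\big(A_Z^\T\nu(Z)\big).
\]
Both are bounded, and $\tau_D\lesssim\tau_R$.

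\begin{theorem}\label{T.D}
Assume \eqref{E.S}. The following are equivalent:
\begin{enumerate}
\item $\tau_D$ is a Carleson function;
\item $(D_\LL)_p$ is solvable for some $1<p<\infty$;
\item $(D_{\LL^*})_p$ is solvable for some $1<p<\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T.R}
Assume \eqref{E.S} and let $1<p<\infty$. Then $(R_\LL)_p$ is solvable if and only if $(D_{\LL^*})_{p'}$ is solvable and $\tau_R$ is a Carleson function. In particular, $(R_\LL)_p$ is solvable for some $p$ if and only if $\tau_R$ is a Carleson function.
\end{theorem}

No Carleson norm is assumed small. On the half-space, the Dirichlet problem is decided by the time averages of $a_{nn}$, and the Regularity problem by those of the last row of $A$. The other entries may depend on time arbitrarily. Theorem \ref{T.R} also determines which alternative of the dichotomy in \cite{Din} occurs for each operator satisfying \eqref{E.S}.

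The conditions can be verified without any time regularity.

\begin{theorem}\label{T.classes}
In each of the following cases $\alpha$ and $\tau_R$ are Carleson functions. Hence the Dirichlet and Regularity problems for $\LL$ and $\LL^*$ are solvable for some exponents.
\begin{enumerate}
\item $\alpha\,dZ/\delta$ is a Carleson measure.
\item $A=\sum_{i=1}^mc_i(t)A^i(X,t)$, where $c_i\in L^\infty(\R)$, each $A^i$ is bounded, and $\big(\fint_{B_Z}|A^i-\fint_{B_Z}A^i|^2\big)^{1/2}$ is a Carleson function.
\end{enumerate}
\end{theorem}

Case (2) with $m=1$ and $c_1=1$ contains the problem raised in \cite{Din}. It also allows arbitrary measurable switching in time between finitely many operators of the classical Carleson class. The exponent $1$ in case (1) is optimal.

\begin{theorem}\label{T.counter}
Let $\om$ be the half-space and $0<\eps<\frac14$. There is a function $a=a(x_n,t)$, smooth in $\om$ and continuous on $\overline\om$, with $|a-1|\le\eps$ and
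\begin{equation}\label{E.counter}
 \int_0^\infty\sup_t|x_n\pd_na|^q\,\frac{dx_n}{x_n}\le C_q\eps^q\qquad\text{for every }q>1,
\end{equation}
such that for $A=aI$ neither $(D_\LL)_p$ nor $(R_\LL)_p$ is solvable for any $p$. For $A=I+(a-1)(e_1\otimes e_n+e_n\otimes e_1)$ the Dirichlet problem is solvable for some $p$, while the Regularity problem is solvable for no $p$.
\end{theorem}

For sufficiency we write the rough part of the conormal as a time derivative and absorb it into a corrector. This gives explicit approximate solutions. We use them in an integration by parts of Kenig--Pipher type \cite{KP}, and in a duality with the Poisson problem as in \cite{MPT}. The treatment of the tangential terms is related to Feneuil's proof \cite{Fen} of the elliptic Regularity theorem of \cite{DHP,MPT}.

For necessity we show that a solution with affine boundary values is nearly affine at most scales, under \eqref{E.S} alone. This adapts the excess decay of David, Li and Mayboroda \cite{DLM}. The time oscillation of the coefficients can then be read off from the boundary flux of the solution. Related uses of the flux, for elliptic measure, appear in \cite{FKP,BTZ}.

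Sections \ref{S.notation} and \ref{S.quoted} contain the notation and the quoted results. Section \ref{S.approx} constructs the approximate solutions. Sections \ref{S.suff} and \ref{S.nec} prove the two directions of Theorems \ref{T.D} and \ref{T.R}. Section \ref{S.ex} proves Theorems \ref{T.classes} and \ref{T.counter}.

\section{Notation}\label{S.notation}

A point $Z=(X,t)=(x,x_n,t)$ lies over $z=(x,t)$. We identify $\pom$ with $\R^{n-1}\times\R$ through $\pi(z)=(x,\phi(z),t)$ and use the measure $dz$, which is comparable to surface measure. Distances are taken in the norm $\max(|X|,|t|^{1/2})$. Boundary balls are denoted by $\Delta_r(z)$, and $M$ is the maximal operator over them. The operators $\nabla$ and $\divg$ are spatial. Put
\begin{align*}
 T(z',r)&:=\{Z:\ z\in\Delta_r(z'),\ 0<x_n-\phi(z)<r\},\\
 \Gamma_a(z')&:=\{Z\in\om:\ \|z-z'\|<a\delta(Z)\}.
\end{align*}
We have $\delta\approx x_n-\phi$. A measure $\mu$ is Carleson if $\mu(T(z,r))\le Cr^{n+1}$. Let
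\[
 N(g):=\sup_{\Gamma_a}|g|,\qquad
 \Nt(g):=\sup_{Z\in\Gamma_a}\Big(\fint_{B_Z}|g|^2\Big)^{1/2},\qquad
 \Ar(g):=\Big(\iint_{\Gamma_a}\frac{|g|^2}{\delta^{n+2}}\Big)^{1/2}.
\]
A change of aperture changes their $L^p$ norms by a bounded factor. Implicit constants depend on $n$, the character of $\om$, ellipticity, the exponents, and the constants in the hypotheses of the statement being proved.

Let $u_f$ be the parabolic measure solution with datum $f$. Solvability of $(D_\LL)_p$ means that $\|N(u_f)\|_p\lesssim\|f\|_p$ for $f\in C_c$. Solvability of $(R_\LL)_p$ means that
\[
 \|\Nt(\nabla u_f)\|_p\lesssim\|f\|_{1,p}:=\|\nabla_xf\|_p+\|D_t^{1/2}f\|_p,
 \qquad f\in C_c^\infty(\R^{n-1}\times\R).
\]
This agrees with the definition in \cite[\S2]{Din}. Reversing time and transposing $A$ exchanges $\LL$ and $\LL^*$ and preserves $\alpha$ and $\tau_D$.

\subsection{Cubes}
Decompose $\om$ into parabolic Whitney cubes $W$ of side $r_W\approx\delta$, whose doubles $W^*$ have diameter at most $\delta/100$. Let $\eta_W$ be a smooth partition of unity with $\supp\eta_W\subset W^*$ and the usual derivative bounds. For smooth $g$ put
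\[
 |g|_m:=\sum_{1\le|\sigma|+2j\le m}\delta^{|\sigma|+2j}\,|\pd_X^\sigma\pd_t^jg| .
\]
Parabolic dyadic cubes on the boundary are denoted by $Q$ and have side $r_Q$. The regions
\[
 W_Q:=\{Z:\ z\in Q,\ r_Q/2<x_n-\phi(z)\le r_Q\}
\]
tile $\om$. We write $\tau_{D,Q}$ and $\tau_{R,Q}$ for the suprema of $\tau_D$ and $\tau_R$ over $W_Q$.

\subsection{The numbers $\tau_I$}
Call $\psi$ \emph{adapted} to $I$ if $\psi\in H^1_0(I)$ and $|I|^3\int|\psi'|^2\le1$. Then $|\psi|\le|I|^{-1}$ and $|\psi(s)-\psi(s')|\le|I|^{-3/2}|s-s'|^{1/2}$. For scalar $g$, integration by parts gives
\begin{equation}\label{E.taudual}
 \tau_I(g)=\sup\Big\{\Big|\int g\psi\Big|:\ \psi\text{ adapted to }I,\ \int\psi=0\Big\}.
\end{equation}
If $I=(s_0,s_1)$, the best affine approximation $l$ of $\mathsf G$ has slope
\[
 \bar g=6|I|^{-3}\int_Ig(s)(s-s_0)(s_1-s)\,ds,
\]
which is an average of $g$. With $\Psi:=\mathsf G-l$ we have
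\begin{equation}\label{E.tausplit}
 g=\bar g+\Psi',\qquad \fint_I|\Psi|^2=|I|^2\tau_I(g)^2,\qquad|\Psi|\lesssim|I|\,\|g\|_\infty .
\end{equation}

\section{Quoted parabolic results}\label{S.quoted}

\subsection{The regularised distance}\label{ss.rho}
Let $P_\lambda$ be convolution on $\R^{n-1}\times\R$ with the parabolic dilate of a smooth, compactly supported, nonnegative bump of integral one, even in each variable. For small fixed $\gamma>0$ one has $|\pd_\lambda P_{\gamma\lambda}\phi|\le\frac12$. Hence
\[
 x_n=\rho+P_{\gamma\rho}\phi(z)
\]
defines a smooth function $\rho\approx\delta$ on $\om$, with $|\nabla\rho|\lesssim1$ and $\frac23\le\pd_n\rho\le2$. By \cite[Chapter I, Lemma A]{HLmem}, every derivative
\begin{equation}\label{E.derivs}
 \lambda^{|\sigma|+i+2j-1}\,\pd_x^\sigma\pd_\lambda^i\pd_t^jP_\lambda\phi,\qquad i+j\ge1\ \text{ or }\ |\sigma|\ge2,
\end{equation}
is a Carleson function on the half-space $\{\lambda>0\}$. The chain rule, and the Sobolev embedding on Whitney balls, show that
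\[
 \fg(Z):=\sup_{B_Z}\big(|\pd_n\rho-1|+\delta|\pd_t\rho|+\delta^3|\pd_t^2\rho|+|\nabla\rho|_3\big)
\]
is a Carleson function.

\subsection{Green function and parabolic measure}
Let $\omega^{*,Z}$ be the parabolic measure of $\LL^*$. Let $\Gr(Y,Z)$ be the Green function, with $\LL\Gr(\cdot,Z)=-\delta_Z$ and $\LL^*\Gr(Y,\cdot)=-\delta_Y$. The following facts hold for bounded measurable $A$; see \cite{Ar,N}, \cite[Chapter I]{HLmem} and \cite[\S3]{Din}.

There are $\varkappa>0$ and $C_0$ such that
\begin{gather}
 0\le\Gr(Y,Z)\lesssim\|Y-Z\|^{-n}\min\{1,\ \delta(Y)/\|Y-Z\|\}^{\varkappa},\label{E.green}\\
 \omega^{*,Z}(\Delta_{C_0r}(z'))\ge\tfrac12\qquad\text{for }Z\in T(z',r).\label{E.bourgain}
\end{gather}
The second estimate follows from boundary H\"older continuity. By these two bounds and the maximum principle,
\begin{equation}\label{E.cfms}
 \Gr(Y,Z)\lesssim r^{-n}\omega^{*,Z}(\Delta_{Cr}(z')),\qquad Y\in T(z',r),\quad\|Z-Y\|\ge r.
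\end{equation}
If $u=\Gr(\cdot,Z)$ and $\varphi\in C_c^\infty(\R^{n+1}\setminus\{Z\})$, then
\begin{equation}\label{E.riesz}
 \int\varphi\,d\omega^{*,Z}=\iint_\om u\,\pd_t\varphi-A\nabla u\cdot\nabla\varphi .
\end{equation}

We also use two solvability criteria, valid for bounded measurable $A$.

\begin{theorem}[\cite{DPP}]\label{T.DPP}
If $\iint_{T(z,r)}|\nabla v|^2\delta\le C\|v\|_\infty^2r^{n+1}$ for all bounded solutions of $\LL^*v=0$ and all $z,r$, then $(D_{\LL^*})_p$ is solvable for some $p<\infty$.
\end{theorem}

\begin{theorem}[\cite{DD}; see also {\cite[\S1]{Din}}]\label{T.DD}
If $(R_\LL)_p$ is solvable, then so is $(D_{\LL^*})_{p'}$.
\end{theorem}

\subsection{Boundary estimates}
\begin{lemma}\label{L.cacc}
Let $w$ be continuous on $\overline{T(z,r)}$, vanish on $\pom$, and solve $\LL w=\divg H+h$ weakly in $T(z,r)$. For a constant $c_0>0$ depending on $\om$,
\[
 \iint_{T(z,c_0r)}|\nabla w|^2+\frac{w^2}{\delta^2}\ \lesssim\ \iint_{T(z,r)}\frac{w^2}{r^2}+|H|^2+\delta^2h^2 .
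\]
\end{lemma}

\begin{proof}
Take a cutoff $\eta$ in a ball of radius $cr$ about $\pi(z)$, and test the equation with $(\pm w-\eps)_+\eta^2$. These functions have compact support in $\om$. Hardy's inequality on vertical lines controls the term with $h$ and the integral of $w^2/\delta^2$. Let $\eps\to0$.
\end{proof}

\begin{lemma}\label{L.krylov}
Let $B=B(t)$ be bounded, measurable and elliptic. Let $w\in L^2_tH^1_X$ solve $\pd_tw=\divg(B\nabla w)$ in $B_1(0)\cap\{x_n>0\}$, with zero trace on $x_n=0$. Then, for some $c\in\R$,
\[
 |w(Z)-cx_n|\le C\|Z\|^{1+\varkappa}\|w\|_{L^2},\qquad\|Z\|<\tfrac12,
\]
where $C$ and $\varkappa>0$ depend only on $n$ and ellipticity.
\end{lemma}

Indeed, $w$ is continuous up to the boundary, is smooth in $X$ in the interior, and solves an equation in nondivergence form. So Krylov's H\"older estimate for $w/x_n$ applies \cite{Kr83}.

\subsection{Square functions}
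For $1<p<\infty$ and a Carleson function $\fc$, the tent space estimates of \cite{CMS,CV} read
\begin{equation}\label{E.tent}
 \iint\frac{|g_1g_2|}\delta\lesssim\|\Ar g_1\|_p\|\Ar g_2\|_{p'},\qquad
 \|\Ar(\fc g)\|_p\lesssim\|Ng\|_p .
\end{equation}

For $f\in C_c^\infty(\R^{n-1}\times\R)$ put $\xi:=(\nabla_xP_\lambda f,0)|_{\lambda=\rho}$. Let $\fs$ be the sum of the absolute values of the expressions \eqref{E.derivs} with $f$ in place of $\phi$ and $|\sigma|+i+2j\le4$, evaluated at $\lambda=\rho$. Then
\begin{equation}\label{E.LP}
 \|N\xi\|_p+\|N\fs\|_p+\|\Ar\fs\|_p\lesssim\|f\|_{1,p}.
\end{equation}
This is standard Littlewood--Paley theory. Each term of $\fs$ is $|\lambda^{-1}\kappa_\lambda*f|$, with $\kappa\in C_c^\infty$ orthogonal to $1,x_1,\dots,x_{n-1}$. It therefore equals $|(\mathbb D^{-1}\kappa)_\lambda*\mathbb Df|$, where $\mathbb D$ is the parabolic derivative of order one with symbol smooth off the origin. The kernel $\mathbb D^{-1}\kappa$ is smooth, has mean zero and decays like $\|z\|^{-n-2}$, and $\|\mathbb Df\|_p\approx\|f\|_{1,p}$.

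For $k\in L^1_{\rm loc}(\R^{n-1}\times\R)$ let $\fo_k(z,r):=\sup|\int k\varphi|$. The supremum is over $\varphi$ of mean zero, supported in $\Delta_r(z)$, with parabolic Lipschitz constant at most $r^{-n-2}$. The intrinsic square function
\[
 \fS k(z):=\Big(\sum_{j\in\mathbb Z}\fo_k(z,2^j)^2\Big)^{1/2}
\]
is bounded on $L^2$ and of weak type $(1,1)$. This is Wilson's theorem \cite{W} for parabolic dilations. The $L^2$ bound follows from almost orthogonality and the weak bound from the Calder\'on--Zygmund decomposition, since the test functions have uniform cancellation and smoothness.

\begin{lemma}[{\cite[Lemma IV.1.12]{DS}}]\label{L.JN}
Let $b_Q\ge0$. Suppose there are $c,C>0$ such that every dyadic $Q_0$ has a subset of measure at least $c|Q_0|$ on which $\sum_{Q\subset Q_0}b_Q^2\one_Q\le C$. Then $\sum_{Q\subset Q_0}b_Q^2|Q|\lesssim|Q_0|$ for all $Q_0$.
\end{lemma}

If $b_Q$ is the supremum over $W_Q$ of a bounded nonnegative function, the conclusion implies that this function is a Carleson function.

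\section{Approximate solutions}\label{S.approx}

From now on \eqref{E.S} is assumed.

\subsection{Splitting the coefficients}
Given points $Z_W\in W$, put $A_W:=A_{Z_W}$, $\nu_W:=\nu(Z_W)$ and
\[
 A_0:=\sum_W\eta_WA_W(t),\qquad \fc_0:=\fg+\sum_W\one_{W^*}|A-A_W| .
\]
Since $\nabla A_0=\sum\nabla\eta_W(A_W-A)$, we have
\begin{equation}\label{E.A0}
 |A-A_0|+\delta|\nabla A_0|\lesssim\fc_0 .
\end{equation}
If $\alpha(Z_W)^2\le\fint_W\alpha^2$ for all $W$, then $\fc_0$ is a Carleson function. No bound for $\pd_tA_0$ is available. The next lemma replaces it.

\begin{lemma}\label{L.split}
Suppose $\tau_D$ is a Carleson function. For suitable points $Z_W$ there are a Carleson function $\fc\ge\fc_0$, a smooth function $\bar a\approx1$, and a locally Lipschitz function $\Psi$, smooth in $X$, such that
\begin{gather}
 \nabla\rho\cdot A_0\nabla\rho=\bar a+\pd_t\Psi+O(\fc),\label{E.splitD}\\
 |\bar a|_4\lesssim\fc,\qquad|\nabla^m\Psi|\lesssim\delta^{2-m}\fc,\qquad
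 |\pd_t\nabla^m\Psi|\lesssim\delta^{-m}\qquad(0\le m\le2).\label{E.splitbd}
\end{gather}
If $\tau_R$ is a Carleson function, we can also find vector fields $\ba$ and $\bPsi$ obeying \eqref{E.splitbd}, with $\ba$ bounded and
\begin{equation}\label{E.splitR}
 A_0^\T\nabla\rho=\ba+\pd_t\bPsi+O(\fc),\qquad \ba\cdot\nabla\rho=\bar a+O(\fc).
\end{equation}
\end{lemma}

\begin{proof}
Choose $Z_W$ where $\alpha^2+\tau_D^2$ is at most its mean over $W$. By \eqref{E.tausplit},
\[
 a_W:=\nu_W\cdot A_W\nu_W=\bar a_W+\Psi_W'\qquad\text{on }I_{Z_W},
\]
and $\bar a_W\approx1$ by ellipticity. Put $\bar a:=\sum\eta_W\bar a_W$, $\Psi:=\sum\eta_W\Psi_W$ and
\[
 \fc:=\fc_0+\sum_W\one_{W^*}\big(\alpha(Z_W)+\tau_D(Z_W)+r_W^{-2}|\Psi_W|\big).
\]
By \eqref{E.tausplit} this is a Carleson function. The bounds for $\Psi$ follow because $\Psi_W$ depends only on $t$ and $\Psi_W'$ is bounded. We have $|\nu_W-\nabla\rho|\lesssim\fg$ on $W^*$, and
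\[
 \pd_t\Psi=\sum\eta_Wa_W-\bar a+\sum\Psi_W\pd_t\eta_W .
\]
This gives \eqref{E.splitD}.

Let $Y\in W^*\cap W'^*$. Then $W^*\subset B_{Z_W}\cap B_{Z_{W'}}$. Integrate
\[
 \bar a_W-\bar a_{W'}=a_W-a_{W'}-\pd_t(\Psi_W-\Psi_{W'})
\]
against a smooth bump of integral one in $W^*$, and move the time derivative to the bump. We obtain $|\bar a_W-\bar a_{W'}|\lesssim\fc(Y)$. Since $\sum\eta_W=1$, it follows that $|\bar a|_4\lesssim\fc$.

For the last assertion, choose $Z_W$ using $\tau_R$ in place of $\tau_D$. Apply the same construction to $A_W^\T\nu_W=\ba_W+\bPsi_W'$, and add the corresponding terms to $\fc$. The splitting \eqref{E.tausplit} is linear, so $\ba_W\cdot\nu_W=\bar a_W$. This gives \eqref{E.splitR}.
\end{proof}

\subsection{The corrector}
For smooth $U$ put
\[
 [U]:=\delta|\nabla^2U|+\delta^2|\nabla^3U|+\delta|\pd_tU|+\delta^2|\nabla\pd_tU| .
\]

\begin{lemma}\label{L.corr}
Let $\fm$ be locally bounded, with $[U]+\fc|\nabla U|\lesssim\fm$. Suppose that
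\begin{equation}\label{E.conormal}
 \nabla\rho\cdot A_0\nabla U=\mathrm{const}+\pd_t\Theta+O(\fm),\qquad
 |\nabla^m\Theta|\lesssim\delta^{2-m}\fm\quad(m=1,2).
\end{equation}
Then $K:=\pd_n\Theta-\frac12\rho^2\pd_n^2U$ satisfies $|K|/\delta+|\nabla K|\lesssim\fm$, and
\[
 \LL(U+K)=\divg H+h,\qquad|H|\lesssim\fm,\qquad|h|\lesssim\fc\fm/\delta
\]
in the sense of distributions.
\end{lemma}

\begin{proof}
The bounds for $K$ are immediate. Write $\epsilon:=\pd_n\rho-1=O(\fc)$ and $V:=A_0\nabla U$. The field
\[
 \pd_n(\rho V)-e_n\divg(\rho V)=V-(V\cdot\nabla\rho)e_n+\epsilon V+\rho\,\pd_nV-\rho(\divg V)e_n
\]
is divergence free. By \eqref{E.A0}, its last three terms are $O(\fm)$, and so is $A\nabla U-V$. Thus \eqref{E.conormal} gives
\[
 \divg(A\nabla U)=\pd_n(V\cdot\nabla\rho)+\divg O(\fm)=\pd_t\pd_n\Theta+\divg O(\fm).
\]
For $U_t:=\pd_tU$ the product rule gives the identity
\begin{align*}
 U_t={}&\pd_n\big(\rho U_t-\tfrac12\rho^2\pd_nU_t\big)+\pd_t\big(\tfrac12\rho^2\pd_n^2U\big)\\
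 &-\epsilon(U_t-\rho\,\pd_nU_t)-\rho\,\pd_t\rho\,\pd_n^2U .
\end{align*}
The first term is $\divg O(\fm)$ and the second line is $O(\fc\fm/\delta)$. Therefore
\[
 \LL U=\pd_tK+\divg O(\fm)+O(\fc\fm/\delta).
\]
Now add $\LL K=-\pd_tK+\divg(A\nabla K)$.
\end{proof}

\subsection{The weight and the extension}

\begin{proposition}\label{P.G}
If $\tau_D$ is a Carleson function, there is a locally Lipschitz function $G\approx\delta$ with $|\nabla G|\lesssim1$ and
\[
 \LL G=\divg H+h,\qquad|H|\lesssim\fc,\qquad|h|\lesssim\fc^2/\delta .
\]
\end{proposition}

\begin{proof}
Take $U:=\rho/\bar a$. Then $[U]\lesssim\fc$ and $\nabla U=\nabla\rho/\bar a+O(\fc)$. By \eqref{E.splitD} and \eqref{E.splitbd},
\[
 \nabla\rho\cdot A_0\nabla U=1+\pd_t(\Psi/\bar a)+O(\fc).
\]
Lemma \ref{L.corr} applies with $\fm=\fc$ and $\Theta=\Psi/\bar a$. Here also $|\pd_tK|\lesssim1/\delta$, by \eqref{E.splitbd}.

It remains to make $U+K$ positive. Let $\varpi$ be smooth, with $|\varpi|\le\frac12$, $\varpi(s)=s$ for $|s|\le\frac14$, and $\varpi'$ compactly supported. Put $G:=U+U\varpi(K/U)\approx\delta$. The difference $K':=U+K-G$ satisfies $|\nabla K'|+\delta|\pd_tK'|\lesssim1$. It vanishes unless $|K|>U/4$, and at such points $\fc\gtrsim1$. Hence $\LL K'=\divg O(\fc)+O(\fc^2/\delta)$.
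\end{proof}

\begin{proposition}\label{P.F}
Suppose $\tau_R$ is a Carleson function and $f\in C_c^\infty(\R^{n-1}\times\R)$. Put $U_0(Z):=P_{\rho(Z)}f(z)$ and $\fm:=\fs+\fc|\xi|$. There is a continuous function $F$ on $\om$ with
\begin{gather*}
 |F-U_0|/\delta+|\nabla F|\lesssim|\xi|+\fs,\\
 \LL F=\divg H+h,\qquad|H|\lesssim\fm,\qquad|h|\lesssim\fc\fm/\delta .
\end{gather*}
Moreover $\|\Ar\fm\|_p\lesssim\|f\|_{1,p}$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
The chain rule gives $\nabla U_0=\xi+O(\fs)$ and $[U_0]+|\xi|_3\lesssim\fs$. Put
\[
 b:=\frac{\ba\cdot\xi}{\bar a},\qquad U:=U_0-\rho b,\qquad\mathbf q:=\xi-b\nabla\rho .
\]
Then $|b|\lesssim|\xi|$ and $|b|_3+|\mathbf q|_3\lesssim\fm$. Consequently $[U]\lesssim\fm$ and $\nabla U=\mathbf q+O(\fm)$. By the second relation in \eqref{E.splitR},
\[
 \ba\cdot\mathbf q=b(\bar a-\ba\cdot\nabla\rho)=O(\fm).
\]
The first relation now gives
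\[
 \nabla\rho\cdot A_0\nabla U=\pd_t\bPsi\cdot\mathbf q+O(\fm)=\pd_t(\bPsi\cdot\mathbf q)+O(\fm).
\]
Apply Lemma \ref{L.corr} with $\Theta=\bPsi\cdot\mathbf q$ and set $F:=U+K$. The bound for $\Ar\fm$ follows from \eqref{E.tent} and \eqref{E.LP}.
\end{proof}

\section{Sufficiency of the conditions}\label{S.suff}

\subsection{The square function estimate}
Put
\[
 \mathcal Cg(z):=\sup_{r>0}r^{-n-1}\iint_{T(z,r)}|g|\,\delta .
\]

\begin{lemma}\label{L.saw}
Suppose $\tau_D$ is a Carleson function. Let $\LL^*v=-g$ in $\om$, with $g$ bounded. Let $S$ be a subset of a boundary ball of radius $r$ on which $N(v)+\mathcal Cg\le m$, where $N$ has aperture $2a+1$. Then
\[
 \iint_{\mathcal R}|\nabla v|^2\delta\lesssim m^2r^{n+1},\qquad
 \mathcal R:=\{\delta<r\}\cap\bigcup_{z\in S}\Gamma_a(z).
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the sum of those $\eta_W$ for which $W^*$ meets $\mathcal R\cap\{\delta>\eps\}$. Then $|v|\le m$ on $\supp\eta$. At a point $Z$ where a derivative of $\eta$ is nonzero, $\delta(Z)$ is comparable to $\eps$, to $r$, or to $\dist(z,S)$. Integration on vertical lines gives
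\begin{equation}\label{E.eta}
 \iint|\nabla\eta|+\delta|\nabla\eta|^2+\delta|\pd_t\eta|\lesssim r^{n+1}.
\end{equation}
Let $G$ be the weight of Proposition \ref{P.G}. Testing the equation of $v$ with $vG\eta^2$ yields
\[
 2\iint G\eta^2A\nabla v\cdot\nabla v
 =2\iint gvG\eta^2-\iint v^2\pd_t(G\eta^2)-\iint\nabla(v^2)\cdot A\nabla(G\eta^2).
\]
Testing the equation of $G$ with $v^2\eta^2$ yields
\[
 -\iint v^2\eta^2\pd_tG-\iint A\nabla G\cdot\nabla(v^2\eta^2)=\iint hv^2\eta^2-H\cdot\nabla(v^2\eta^2).
\]
Substituting the second identity in the first, we find
\begin{align*}
 \iint\delta|\nabla v|^2\eta^2\lesssim{}&m\iint|g|\delta\eta^2+m\iint|\nabla v|\eta\,(\fc\eta+\delta|\nabla\eta|)\\
 &+m^2\iint\big(\fc^2\eta^2/\delta+|\nabla\eta|+\delta|\pd_t\eta|\big).
\end{align*}
Apply Young's inequality to the second term and absorb the part containing $\nabla v$. The remaining terms are $\lesssim m^2r^{n+1}$, by \eqref{E.eta}, the bound on $\mathcal Cg$ and the Carleson property of $\fc$. Let $\eps\to0$.
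\end{proof}

\begin{proof}[Proof that (1) implies (2) and (3) in Theorem \ref{T.D}]
Lemma \ref{L.saw}, with $g=0$ and $S=\Delta_r(z)$, verifies the hypothesis of Theorem \ref{T.DPP}. This gives (3), and time reversal gives (2).
\end{proof}

\begin{lemma}\label{L.SN}
For $v$ and $g$ as in Lemma \ref{L.saw} and $1<q<\infty$,
\[
 \|\Ar(\delta\nabla v)\|_q\lesssim\|Nv\|_q+\|\mathcal Cg\|_q .
\]
\end{lemma}

\begin{proof}
Fix a compact set $\mathcal K\subset\om$. Let $S_a$ be $\Ar(\delta\nabla v\,\one_{\mathcal K})$ with aperture $a$; it belongs to $L^q$. Let $Q$ be a Whitney cube of the open set $\{S_{a+1}>\lambda\}$. For $z\in Q$, the part of $\Gamma_a(z)$ where $\delta\ge Cr_Q$ lies in $\Gamma_{a+1}(z^*)$ for some $z^*$ outside that set. So if $S_a(z)>2\lambda$, the lower part of the cone contributes at least $3\lambda^2$ to $S_a(z)^2$. By Fubini's theorem and Lemma \ref{L.saw},
\[
 \big|\{z\in Q:\ S_a>2\lambda,\ Nv+\mathcal Cg\le\eps\lambda\}\big|\lesssim\eps^2|Q| .
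\]
Sum over $Q$ and integrate in $\lambda$. Since $\|S_{a+1}\|_q\lesssim\|S_a\|_q$, a small choice of $\eps$ gives the estimate for $S_a$. Finally let $\mathcal K$ exhaust $\om$.
\end{proof}

\subsection{The Regularity estimate}

\begin{proof}[Proof of sufficiency in Theorem \ref{T.R}]
Assume that $\tau_R$ is a Carleson function and that $(D_{\LL^*})_{p'}$ is solvable. Let $f\in C_c^\infty$, $u:=u_f$ and $w:=u-F$, with $F$ from Proposition \ref{P.F}.

The function $|\xi|+\fs$ is at most $C_f\min(1,\delta^{-n-2})$, and it vanishes unless $\dist(z,\supp f)\lesssim\delta$. Hence $H,\delta h\in L^2(\om)$. Also $w$ is bounded, continuous on $\overline\om$ and zero on $\pom$.\medskip

\noindent\emph{Step 1: linearisation.} Let $\Delta_W$ be the boundary ball of radius $Cr_W$ centred under $W$, with $C$ large. Put
\[
 m_W:=\frac1{r_W}\fint_W|w|,\qquad\mathcal M:=\sup_Wm_W\one_{\Delta_W}.
\]
We claim that $\|\mathcal M\|_p\lesssim\|f\|_{1,p}$. It suffices to take the supremum over finitely many cubes. Then $\mathcal M=\sum m_W\one_{E_W}$ with disjoint sets $E_W\subset\Delta_W$. For $\psi\ge0$ with $\|\psi\|_{p'}=1$,
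\[
 \int\mathcal M\psi=\iint wg,\qquad
 g:=\operatorname{sgn}(w)\sum_W\frac{\one_W}{r_W|W|}\int_{E_W}\psi .
\]
The $E_W$ are disjoint, so $\mathcal Cg\lesssim M\psi$.\medskip

\noindent\emph{Step 2: the adjoint solution.} Let $v(Z):=\iint\Gr(Y,Z)g(Y)\,dY$. Then $\LL^*v=-g$, and $v$ vanishes continuously on $\pom$. By \eqref{E.green}, $v=O(\|Z\|^{-n-\varkappa})$ at infinity. We also have
\[
 r_W^{-2}\iint_W\Gr(Y,Z)\,dY\lesssim\omega^{*,Z}(\Delta_W).
\]
For $Z$ near $W$ this follows from \eqref{E.green} and \eqref{E.bourgain}, and for other $Z$ from \eqref{E.cfms}.

Choose continuous $\psi_W$ with $\one_{\Delta_W}\le\psi_W\le\one_{2\Delta_W}$, and set
\[
 \Phi:=\sum_W\frac{\psi_W}{|\Delta_W|}\int_{E_W}\psi .
\]
Then $|v(Z)|\lesssim\int\Phi\,d\omega^{*,Z}$. For every $\varphi\in L^p$ we have $\int\Phi|\varphi|\lesssim\int\psi\,M\varphi$, so $\|\Phi\|_{p'}\lesssim1$. Solvability of $(D_{\LL^*})_{p'}$ and Lemma \ref{L.SN} give
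\begin{equation}\label{E.v}
 \|Nv\|_{p'}+\|\Ar(\delta\nabla v)\|_{p'}\lesssim1 .
\end{equation}

\noindent\emph{Step 3: the pairing.} For $\eta\in C_c^\infty(\om)$, test the equation $\LL w=-\divg H-h$ with $v\eta$, and the equation of $v$ with $w\eta$. This gives
\begin{align*}
 \iint wg\eta={}&\iint(hv-H\cdot\nabla v)\eta\\
 &+\iint(wA^\T\nabla v-vA\nabla w-vH)\cdot\nabla\eta+wv\,\pd_t\eta .
\end{align*}
Let $\eta$ be the product of a cutoff to $\{\rho>\eps\}$ and a cutoff to $B_R(0)$. The terms containing derivatives of the first cutoff are bounded by
\[
 C\iint_{B_{2R}\cap\{\rho<2\eps\}}\big(|\nabla w|+|H|+|w|/\delta\big)\big(|\nabla v|+|v|/\delta\big).
\]
This tends to zero with $\eps$, by Lemma \ref{L.cacc}. The same lemma, the interior Caccioppoli inequality and the decay of $v$ show that the terms containing derivatives of the second cutoff are $O(R^{-\varkappa})$. Letting $\eps\to0$ and $R\to\infty$, and using \eqref{E.tent} and \eqref{E.v}, we obtain
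\[
 \int\mathcal M\psi\lesssim\iint\frac{\fm\,(\delta|\nabla v|+\fc|v|)}\delta\lesssim\|\Ar\fm\|_p\lesssim\|f\|_{1,p}.
\]
This proves the claim.\medskip

\noindent\emph{Step 4: the gradient.} Let $Z\in\Gamma_a(z')$ and $B':=B_{3\delta(Z)/4}(Z)$. The interior Caccioppoli and local boundedness estimates, applied to the solution $u-U_0(Z)$, give
\[
 \Big(\fint_{B_Z}|\nabla u|^2\Big)^{1/2}\lesssim\frac1{\delta(Z)}\fint_{B'}|u-U_0(Z)|
 \lesssim\mathcal M(z')+\sup_{B'}(|\xi|+\fs).
\]
The claim and \eqref{E.LP} now give $\|\Nt(\nabla u)\|_p\lesssim\|f\|_{1,p}$.
\end{proof}

\section{Necessity of the conditions}\label{S.nec}

In this section we assume only \eqref{E.S}, and choose the points $Z_W$ so that $\fc_0$ is a Carleson function. For a large fixed $C$ put
\[
 \beta(z,r):=\Big(\fint_{T(z,Cr)}\fc_0^2\Big)^{1/2}.
\]
By Fubini's theorem, for every boundary ball $\Delta_R$,
\begin{equation}\label{E.beta}
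 \int_{\Delta_R}\sum_{2^j\le R}\beta(z,2^j)^2\,dz\lesssim\iint_{T(CR)}\frac{\fc_0^2}\delta\lesssim R^{n+1}.
\end{equation}
Here $T(CR)$ is a box of size comparable to $R$ over $\Delta_R$.

Let $T=T(z,r)$, let $A_T(s)$ be the mean of $A(\cdot,s)$ over the time slice of $T$, and let $Z\in T$ have $\delta(Z)\approx r$. Then
\begin{equation}\label{E.box}
 \fint_T|A-A_T|^2+|\nabla\rho-\nu(Z)|^2+|\pd_n\rho-1|^2+\delta^2|\pd_t\rho|^2\lesssim\beta(z,r)^2 .
\end{equation}
To see this, note that each slice of $T$ is bi-Lipschitz equivalent to a cylinder. It therefore supports the weighted Poincar\'e inequality
\[
 \int\Big|g-\fint g\Big|^2\lesssim\int\delta^2|\nabla g|^2 .
\]
Applied to $A_0$, together with \eqref{E.A0}, this bounds the first term. Applied to $\nabla\rho$, it reduces the second term to the oscillation of $\nabla\rho$ on the part of $T$ where $\delta\approx r$. That oscillation is $\lesssim\beta$ because $\fg$ contains suprema over Whitney balls. The last two terms are controlled by $\fg$ directly.

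\subsection{Solutions with affine boundary values}
Let $\pp$ be an affine function of $X$. Suppose that $\LL u=0$ in $T=T(z,r)$, that $u$ is continuous on $\overline T$, and that $u=\pp$ on $\pom\cap\overline T$. Put $w:=u-\pp$ and
\[
 E(z,r):=\min_{c\in\R}\frac1r\Big(\fint_T|w-c\rho|^2\Big)^{1/2},\qquad
 D(z,r):=|\nabla\pp|+\frac1r\Big(\fint_Tw^2\Big)^{1/2}.
\]
Let $c=c(z,r)$ be the minimiser, so that $|c|+E\lesssim D$. The function $w_c:=w-c\rho$ vanishes on $\pom$. Since $A_T$ does not depend on $X$, we have $\LL w_c=\divg H+h$ with
\[
 H=-(A-A_T)\nabla\pp-c\,(A\nabla\rho-A_T\nu(Z)),\qquad h=c\,\pd_t\rho .
\]
By \eqref{E.box} and Lemma \ref{L.cacc},
\begin{equation}\label{E.wc}
 \fint_T|H|^2+\delta^2h^2\lesssim\beta^2D^2,\qquad
 \fint_{T(z,c_0r)}|\nabla w_c|^2+\frac{w_c^2}{\delta^2}\lesssim E^2+\beta^2D^2 .
\end{equation}

\begin{lemma}\label{L.decay}
There are $\theta=2^{-m}$ and $C$ such that
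\[
 E(z,\theta r)\le\tfrac12E(z,r)+C\beta(z,r)D(z,r).
\]
\end{lemma}

\begin{proof}
We always have $E(z,\theta r)\le C_\theta E(z,r)$. It is therefore enough to find $\theta$ and $\eps$ such that $\beta D\le\eps E$ implies $E(z,\theta r)\le\frac12E(z,r)$.

Suppose that for a given $\theta$ there is no such $\eps$. After translation and rescaling we have a sequence of counterexamples with $\pi(z)=0$, $r=1$, $E_j>0$ and $\beta_jD_j/E_j\to0$. Since $E_j\lesssim D_j$, also $\beta_j\to0$.

Pass to a subsequence along which $\phi_j$ and $\rho_j$ converge locally uniformly, and $A_{T_j}(t)$ converges weak-$*$ to an elliptic matrix $B(t)$. By \eqref{E.box} the limit of $\rho_j$ on the limiting box is a function $\nu_\infty\cdot X$ with $\nu_\infty\ne0$. The limiting graph is therefore the hyperplane $\nu_\infty\cdot X=0$ near the origin.

Let $v_j$ be $w_c/E$ for the $j$th example, extended by zero below the graph. By \eqref{E.wc}, the $v_j$ are bounded in $L^2_tH^1_X$ on a fixed ball about $0$, and $v_j/\delta$ is bounded in $L^2$ there. Away from the limiting hyperplane, their equations bound $\pd_tv_j$ in $L^2_tH^{-1}_X$. The Aubin--Lions lemma and the bound for $v_j/\delta$ give a subsequence converging strongly in $L^2$ to a function $v$. For a test function $\varphi$ supported above the hyperplane,
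\[
 \iint A_j\nabla v_j\cdot\nabla\varphi=-\iint v_j\divg\big(A_{T_j}^\T\nabla\varphi\big)+o(1).
\]
The right-hand sides of the equations tend to zero by \eqref{E.wc}. Hence $\pd_tv=\divg(B\nabla v)$ above the hyperplane, with zero trace on it.

By Lemma \ref{L.krylov}, after a rotation, $|v-c'\nu_\infty\cdot X|\le C\theta^{1+\varkappa}$ on the box of size $\theta$. Comparing $v_j$ with $c'\rho_j$ gives
\[
 \limsup_j\frac{E_j(z,\theta)}{E_j(z,1)}\le C\theta^\varkappa,
\]
with $C$ independent of $\theta$. For small $\theta$ this is a contradiction.
\end{proof}

\subsection{The boundary flux}
Fix a dyadic cube $Q_0$ of side $R$, a ball $\Delta^*$ of radius comparable to $R$ containing the $R$-neighbourhood of $Q_0$, and $0<\eps_0\le1$. Suppose that $u$ and $\pp$ are as above in $T(z,\eps_0R)$ for every $z\in\Delta^*$, and that
\begin{equation}\label{E.DD}
 \DD(z):=\sup_{r\le\eps_0R}D(z,r)\qquad\text{satisfies}\qquad\int_{\Delta^*}\DD\lesssim|Q_0| .
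\end{equation}
For $\varphi\in C_c^\infty$ supported in $\{z\in\Delta^*,\ x_n-\phi<\eps_0R\}$ define
\[
 \Lambda(\varphi):=\iint_\om w\,\pd_t\varphi-A\nabla u\cdot\nabla\varphi .
\]
This vanishes if $\varphi$ is supported in $\om$, because $\pp$ does not depend on $t$. We may thus multiply $\varphi$ by a smooth function of $\rho/\eps$ which equals one near $\pom$ and vanishes for $\rho>2\eps$. By Lemma \ref{L.cacc}, the mean of $|\nabla u|+|w|/\eps$ over $T(z,C\eps)$ is $\lesssim\DD(z)$. Averaging in $z$ and letting $\eps\to0$, we get $|\Lambda(\varphi)|\lesssim\int|\varphi\circ\pi|\,\DD$. Hence there is a function $k$ on $\Delta^*$ with
\begin{equation}\label{E.flux}
 \Lambda(\varphi)=\int(\varphi\circ\pi)\,k\,dz,\qquad|k|\lesssim\DD .
\end{equation}
By mollification this extends to continuous $\varphi$ with $\nabla\varphi,\pd_t\varphi\in L^2$ and the same support. We extend $k$ by zero.

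Let $C_1$ be a large power of two, and let $\mathcal Q$ be the family of dyadic $Q\subset Q_0$ with $C_1r_Q\le\eps_0R$. For $z\in Q\in\mathcal Q$ and $r=C_1r_Q$ put
\[
 c_Q(z):=c(z,r),\qquad e_Q(z):=\fo_k(z,r)+E(z,r)+\beta(z,r)\DD(z).
\]

\begin{proposition}\label{P.flux}
Let $z\in Q\in\mathcal Q$. Then $|c_Q(z)|\lesssim\DD(z)$, and the following hold.
\begin{enumerate}
\item For every $Z\in W_Q$, with $\nu=\nu(Z)$,
\[
 \tau_{I_Z}\big(\nu\cdot A_Z(\nabla\pp+c_Q(z)\nu)\big)\lesssim e_Q(z).
\]
\item If $\pp=0$ and $k\ge0$, then $\fint_Qk\lesssim|c_Q(z)|+e_Q(z)$.
\end{enumerate}
Moreover, for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{E.sume}
 \DD(z)+\sum_{z\in Q\in\mathcal Q}e_Q(z)^2\le C_\eta
\end{equation}
for all $z\in Q_0$ outside a set of measure $\eta|Q_0|$.
\end{proposition}

\begin{proof}
Write $T=T(z,r)$, $c=c_Q(z)$ and $\DD=\DD(z)$. Take
\[
 \varphi(y,y_n,s):=\psi(s)\zeta(y)\chi(y_n).
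\]
Here $\psi$ is adapted to $I_Z$, and $\zeta$ is a nonnegative bump of radius $r_Q$ and integral one centred under $Z$. The cutoff $\chi$ has scale $r_Q$ and equals one in a neighbourhood of the graph over $\supp(\psi\zeta)$. If $C_1$ is large, then $B_Z$ and $\om\cap\supp\varphi$ lie in $T(z,c_0r)$. We have
\begin{equation}\label{E.phi}
 \|\nabla\varphi\|_{L^2}+r\|\pd_t\varphi\|_{L^2}\lesssim|T|^{-1/2}.
\end{equation}

Write $w=w_c+c\rho$ in $\Lambda(\varphi)$. By \eqref{E.wc} and \eqref{E.phi}, the terms containing $w_c$ are $O(E+\beta\DD)$.

Next, $\rho=\pd_n(\rho^2/2)-(\pd_n\rho-1)\rho$, and $\pd_n\varphi$ vanishes near $\pom$. Integrating by parts in $y_n$ and in $s$, and using \eqref{E.box}, we get
\[
 \iint_\om\rho\,\pd_t\varphi=\iint_\om\rho\,\pd_t\rho\,\pd_n\varphi-\iint_\om(\pd_n\rho-1)\rho\,\pd_t\varphi=O(\beta).
\]

The remaining term is $-\iint A(\nabla\pp+c\nabla\rho)\cdot\nabla\varphi$. By \eqref{E.box} and Jensen's inequality, $\fint_{I_Z}|A_Z-A_T|^2\lesssim\beta^2$. So this term equals $-\iint V\cdot\nabla\varphi+O(\beta\DD)$, where
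\[
 V(s):=A_Z(s)(\nabla\pp+c\nu).
\]
Since $V$ does not depend on $Y$ and $\rho$ vanishes on $\pom$,
\[
 \iint_\om(V\cdot\nabla\varphi)\,\pd_n\rho=-\iint_\om\rho\,V\cdot\nabla\pd_n\varphi=\iint_\om(V\cdot\nabla\rho)\,\pd_n\varphi .
\]
We replace $\pd_n\rho$ by $1$ on the left and $\nabla\rho$ by $\nu$ on the right, with error $O(\beta\DD)$. Also $\int_\phi^\infty\chi'=-1$. Collecting terms and using \eqref{E.flux}, we arrive at
\begin{equation}\label{E.key}
 \Big|\int k\,\psi\zeta-\int\psi(s)\,\nu\cdot A_Z(s)(\nabla\pp+c\nu)\,ds\Big|\lesssim E(z,r)+\beta(z,r)\DD .
\end{equation}

If $\psi$ has mean zero, then $\psi\zeta$ is a bounded multiple of a test function for $\fo_k(z,r)$. Thus \eqref{E.key} and \eqref{E.taudual} prove (1).

For (2) take $\psi\ge0$ with $\int\psi\approx1$. Choose a nonnegative Lipschitz bump $\Phi$ of scale $r_Q$, with $\Phi\gtrsim|Q|^{-1}$ on $Q$ and $\int\Phi=\int\psi\zeta$. Then
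\[
 \fint_Qk\lesssim\int k\Phi\le\int k\,\psi\zeta+C\fo_k(z,r),
\]
and \eqref{E.key} applies.

Finally, Lemma \ref{L.decay} gives
\[
 \sum_{2^j\le\eps_0R}E(z,2^j)^2\lesssim\DD(z)^2\Big(1+\sum_{2^j\le\eps_0R}\beta(z,2^j)^2\Big).
\]
Now \eqref{E.sume} follows from \eqref{E.beta}, \eqref{E.DD}, Chebyshev's inequality and the weak $(1,1)$ bound for $\fS k$.
\end{proof}

The cubes $Q\subset Q_0$ outside $\mathcal Q$ belong to boundedly many generations. Since $\tau_D$ and $\tau_R$ are bounded, they do not affect the hypothesis of Lemma \ref{L.JN}.

\subsection{Conclusion of the proofs}

\begin{proof}[Proof that (2) and (3) each imply (1) in Theorem \ref{T.D}]
By time reversal we may assume that $(D_{\LL^*})_{p'}$ is solvable for some $p$. Fix $Q_0$. By \eqref{E.bourgain} there is a point $Z_0$ above its centre with $\delta(Z_0)\approx R$ and $\omega^{*,Z_0}(Q_0)\ge\frac12$. Solvability gives
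\[
 \Big|\int f\,d\omega^{*,Z_0}\Big|\lesssim|Q_0|^{-1/p'}\|f\|_{p'},\qquad f\in C_c .
\]
Hence $|Q_0|\,d\omega^{*,Z_0}=k\,dz$, where $k\ge0$, $\fint_{Q_0}k\ge\frac12$ and $\|k\|_p\lesssim|Q_0|^{1/p}$.

Take $u:=|Q_0|\,\Gr(\cdot,Z_0)$ and $\pp=0$, and fix $\eps_0$ so that $\eps_0R\le\delta(Z_0)/4$. By \eqref{E.cfms} we have $\DD\lesssim Mk$, so \eqref{E.DD} holds. By \eqref{E.riesz}, the flux density of $u$ on $\Delta^*$ is $k$.

Part (1) of Proposition \ref{P.flux} says that $|c_Q|\tau_{D,Q}\lesssim e_Q$. With part (2) and the boundedness of $\tau_D$, this gives
\begin{equation}\label{E.tauk}
 \tau_{D,Q}\fint_Qk\lesssim e_Q(z),\qquad z\in Q\in\mathcal Q .
\end{equation}
Let $O$ be the union of the maximal dyadic $Q\subset Q_0$ with $\fint_Qk<\frac14$. Then $\int_{Q_0\setminus O}k\ge\frac14|Q_0|$, and H\"older's inequality gives $|Q_0\setminus O|\ge c|Q_0|$. Apply \eqref{E.sume} with $\eta=c/2$. By \eqref{E.tauk}, the sum $\sum_{Q\subset Q_0}\tau_{D,Q}^2\one_Q$ is bounded on a set of measure at least $c|Q_0|/2$. Lemma \ref{L.JN} yields
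\begin{equation}\label{E.tauD}
 \sum_{Q\subset Q_0}\tau_{D,Q}^2|Q|\lesssim|Q_0|\qquad\text{for every }Q_0 .
\end{equation}
So $\tau_D$ is a Carleson function.
\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{T.R}]
Assume $(R_\LL)_p$. By Theorem \ref{T.DD}, $(D_{\LL^*})_{p'}$ is solvable, and so \eqref{E.tauD} holds.

Fix $Q_0$, with centre $(x^0,t^0)$, and $1\le i\le n-1$. Put $\pp:=x_i-x_i^0$. Let $f$ be $\pp$ multiplied by a smooth cutoff of scale $R$ which equals one on $2\Delta^*$. Then $\|f\|_{1,p}\lesssim|Q_0|^{1/p}$. Let $u:=u_f$.

Let $z\in\Delta^*$ and $r\le\eps_0R$, with $\eps_0$ small. Near $\pi(z)$ the function $(|u-\pp(\pi(z))|-Cr)_+$, extended by zero below the graph, is a subsolution. It is bounded by $|w|$. Local boundedness, followed by integration of $\pd_nw$ on vertical lines, gives
\[
 \frac1r\sup_{T(z,r)}|w|\lesssim1+\frac1r\fint_{T(z,Cr)}|w|
 \lesssim1+\fint_{T(z,Cr)}|\nabla u|\lesssim1+M\big(\Nt(\nabla u)\big)(z).
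\]
Thus $(R_\LL)_p$ implies \eqref{E.DD}.

By Proposition \ref{P.flux}, for $z\in Q\in\mathcal Q$ and $Z\in W_Q$,
\[
 \tau_{I_Z}\big(\nu(Z)\cdot A_Ze_i\big)\lesssim e_Q(z)+\DD(z)\,\tau_{D,Q}.
\]
The vectors $e_1,\dots,e_{n-1},\nu(Z)$ form a uniformly nondegenerate basis, since $\nu_n\ge\frac23$. Hence $\tau_{R,Q}$ is controlled by $\tau_{D,Q}$ and these $n-1$ right-hand sides. By \eqref{E.sume} and \eqref{E.tauD}, the sum $\sum_{Q\subset Q_0}\tau_{R,Q}^2\one_Q$ is bounded on half of $Q_0$. Lemma \ref{L.JN} shows that $\tau_R$ is a Carleson function.
\end{proof}

If $\tau_R$ is a Carleson function then so is $\tau_D$, and Theorem \ref{T.D} provides an exponent for which $(D_{\LL^*})_{p'}$ is solvable. This gives the last sentence of Theorem \ref{T.R}.

\section{Sufficient conditions and a counterexample}\label{S.ex}

\begin{proof}[Proof of Theorem \ref{T.classes}]
Both hypotheses are preserved by time reversal and transposition, so it is enough to consider $\LL$.\medskip

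\noindent\emph{Case (1).} Since $\alpha$ is bounded, \eqref{E.S} holds. Choose $Z_W$ with $\alpha(Z_W)\le\fint_W\alpha$. Let $\alpha_Q$ be the sum of $\alpha(Z_W)$ over the cubes $W$ with $C^{-1}r_Q\le r_W\le Cr_Q$ and $\dist(W,\pi(Q))\le Cr_Q$, where $C$ is large. Then
\begin{equation}\label{E.alphaQ}
 \sum_{Q\subset Q_0}\alpha_Q|Q|\lesssim|Q_0| .
\end{equation}
On the region near $Q$ where $\delta\approx r_Q$, the $L^2$ mean of $|A-A_0|+\delta|\nabla A_0|$ is $\lesssim\alpha_Q$.

Define boundary functions $B_j(z):=A_0(x,\phi(z)+2^j,t)$. For $r_Q=2^j$, integration in $x_n$ shows that $b_Q:=(B_{j-1}-B_j)\one_Q$ satisfies
\[
 \|b_Q\|_2\lesssim\alpha_Q|Q|^{1/2}.
\]
Let $Z\in W_Q$, and let $\psi$ and $\zeta$ be as in the proof of Proposition \ref{P.flux}. The Poincar\'e and trace inequalities on time slices give
\[
 \int\psi A_Z\,ds=\int\psi\zeta B_j\,dz+O(\alpha_Q).
\]
By \eqref{E.taudual} it follows that
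\[
 \tau_{R,Q}\lesssim\alpha_Q+\fo_{B_j}(z,C_12^j),\qquad z\in Q .
\]

Let $r_{Q_0}=2^{j_0}$. We have $B_j=B_{j_0}+\sum b_P$, the sum being over dyadic cubes with $2^j<r_P\le2^{j_0}$. Each $b_P$ contributes only at scales below $r_P$, and hence only at points of a fixed dilate $CP$. Minkowski's inequality gives, on $Q_0$,
\[
 \Big(\sum_{Q\subset Q_0}\tau_{R,Q}^2\one_Q\Big)^{1/2}
 \lesssim\sum_{Q\subset Q_0}\alpha_Q\one_Q+\fS(B_{j_0}\one_{CQ_0})+\sum_{P\subset CQ_0}\one_{CP}\,\fS b_P .
\]
The $L^2$ bound for $\fS$ gives $\int_{CP}\fS b_P\lesssim\alpha_P|P|$. By \eqref{E.alphaQ}, the right-hand side has integral $\lesssim|Q_0|$ over $Q_0$. Chebyshev's inequality and Lemma \ref{L.JN} complete this case.\medskip

\noindent\emph{Case (2).} Let $o(Z)$ be the sum of the mean oscillations of the $A^i$ on $B_Z$. Replacing each $A^i$ by its mean over $B_Z$, we find
\[
 \alpha(Z)\lesssim o(Z),\qquad\tau_R(Z)\lesssim o(Z)+\sum_i\tau_{I_Z}(c_i).
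\]
Regard $c_i$ as a function on $\R^{n-1}\times\R$. By \eqref{E.taudual}, $\tau_{I_Z}(c_i)\lesssim\fo_{c_i}(z,C_1r_Q)$ for $Z\in W_Q$ and $z\in Q$. The $L^2$ bound for $\fS(c_i\one_{CQ_0})$ shows that $\tau_{I_Z}(c_i)$ is a Carleson function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.counter}]
Here $\rho=\delta=x_n$ and $\nu=e_n$. For $m\ge4$ consider the classical Riesz product
\[
 g_m(t):=\operatorname{Im}\prod_{2^m\le k<2^{m+1}}\big(1+i\,2^{-m/2}\cos(4^kt)\big).
\]
We have $|g_m|\le(1+2^{-m})^{2^{m-1}}<2$. The frequencies $\sum\epsilon_k4^k$, with $\epsilon_k\in\{0,\pm1\}$, are distinct. Hence
\[
 \widehat g_m(4^k)=2^{-1-m/2},\qquad2^m\le k<2^{m+1}.
\]
Let $\chi\in C_c^\infty((1,2))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[\frac54,\frac74]$. With $\varsigma:=\log_2(1/x_n)$ put
\[
 a(x_n,t):=1+\eps\sum_{m\ge4}m^{-1/2}\chi(2^{-m}\varsigma)\,g_m(t).
\]
The terms have disjoint supports. So $a$ is smooth in $\om$, $|a-1|\le\eps$, and $a\to1$ uniformly as $x_n\to0$.

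For $2^m\le\varsigma\le2^{m+1}$ we have $|x_n\pd_na|\lesssim\eps2^{-m}$. The integral in \eqref{E.counter} is therefore $\lesssim\eps^q\sum_m2^{m(1-q)}$. This proves \eqref{E.counter}, and \eqref{E.S} follows for both matrices in the theorem.

Now let $\frac542^m+1\le\varsigma\le\frac742^m-1$. The spatial mean $a_Z$ of $a$ is then $1+\eps m^{-1/2}g_m$, and $|I_Z|=x_n^2/2$. Choose $k$ with $\frac14<4^k|I_Z|\le1$, so that $2^m\le k<2^{m+1}$. In \eqref{E.taudual} take
\[
 \psi(s)=c\,|I_Z|^{-1}\sin\big(2\pi(s-t)/|I_Z|\big)\qquad\text{on }I_Z .
\]
Its Fourier transform at $4^k$ has modulus bounded below. Parseval's identity gives
\[
 \int_0^{2\pi}\tau_{I_Z}(a_Z)^2\,dt\gtrsim\eps^2m^{-1}2^{-m}.
\]
The admissible values of $\varsigma$ fill an interval of length at least $2^{m-2}$. Since $\sum_m1/m=\infty$, the function $\tau_{I_Z}(a_Z)$ is not a Carleson function.

For $A=aI$ this function is $\tau_D$, so Theorems \ref{T.D} and \ref{T.R} exclude both problems. For the second matrix, $\tau_D=0$ and $\tau_R=\tau_{I_Z}(a_Z)$. The same two theorems give the remaining assertion.
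\end{proof}

\end{document}
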